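\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{fact}[lemma]{Fact}
\newtheorem*{mainthm}{Main Theorem}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Uniform polynomial bounds for torsion on quaternionic abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an abelian surface with potential quaternionic multiplication over a number field of degree $n$ has at most $cn^{65}$ rational torsion points. The constant $c$ is absolute: it depends neither on the quaternion algebra nor on the order. Once the discriminant of the algebra exceeds $cn^{30}$, the torsion primes are at most $cn$, which is the right order of magnitude. Both bounds come from a theorem on points of low degree on Shimura curves, proved by means of heights. We also show that no obstruction coming from local points can give better than an exponential bound.
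\end{abstract}

\maketitle

\section{Introduction}
\noindent
Let $\mathcal F$ be a class of abelian varieties over number fields. We will say that \emph{torsion is polynomially bounded} in $\mathcal F$ if there are constants $c$ and $\kappa$ such that $\#A(K)[\tors]\le c[K:\Q]^\kappa$ for every member $A/K$ of $\mathcal F$.
\\ \\
Example 1: Elliptic curves with integral $j$-invariant form such a class. Hindry and Silverman \cite{HS} proved the bound $O(n\log n)$ in degree $n\ge2$.
\\ \\
Example 2: So do the CM abelian varieties of any fixed dimension. By work of Silverberg \cite{Sil1}, a torsion point of degree $n$ has order $O(n^2)$, and for a CM elliptic curve its order $N$ satisfies $\varphi(N)\le 6n$.
\\ \\
``Example'' 3: For the class of all elliptic curves, polynomial boundedness is stated as a conjecture in \cite{CP}. The bounds which come from Merel's method \cite{Mer} are at least exponential.
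\\ \\
An abelian variety has \emph{integral moduli} if its reduction is potentially good everywhere. Clark \cite{Cl} (see also \cite{CX}) bounded the torsion of such varieties in every dimension by a local argument. His bounds are exponential in $n$, and Example 1 suggests that this is far from the truth. His basic non-CM example is the class of abelian surfaces with quaternionic multiplication. These fill out infinitely many Shimura curves, and a notable feature of his bound is that it is the same for all of them. Our aim is to obtain a polynomial bound with the same uniformity.
\\ \\
We fix some notation. Let $B/\Q$ be a nonsplit indefinite quaternion algebra of discriminant $D$, and $\OO\subset B$ a maximal order. For $N$ prime to $D$, identify $\OO/N\OO$ with $M_2(\Z/N\Z)$ and let $e=\operatorname{diag}(1,0)$. The curve $X_0^D(N)/\Q$ classifies abelian surfaces $A$ with an action of $\OO$ and a cyclic subgroup $C\subset eA[N]$ of order $N$. On $X_1^D(N)$ one also chooses a generator of $C$ \cite{Buz}. We write $W$ for the product of the Atkin--Lehner involutions $W_p$, $p\mid DN$, of $X_0^D(N)$.

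For points $x=(A,C)$ and $y=(A',C')$, let $m(x,y)$ be the least $m$ such that some $\OO$-linear isogeny $A\to A'$ of degree $m^2$ carries $C$ into $C'$. If there is none, $m(x,y)=\infty$.

\begin{mainthm}
There is an absolute constant $c$ such that the following hold for every $B$ and every number field $K$ of degree $n$. \\
a) Let $x\in X_0^D(N)(K)$ be a non-CM point, with set of Galois conjugates $E$. If $DN>cn^{30}$, then
\[\sum_{y\in E}m(x,Wy)^{-1/2}\ge 1/c.\]
b) Let $A/K$ be an abelian surface such that $B$ embeds in $\End(A_{\overline K})\otimes\Q$. Then
\[\#A(K)[\tors]\le cn^{65}.\]
If $\OO\subset\End_K(A)$ and $A(K)$ has a point of order $N$ prime to $D$, then $N\le cn^{30}$. \\
c) For $A$ as in the first sentence of b), if $D>cn^{30}$ then every prime dividing $\#A(K)[\tors]$ is at most $cn$.
\end{mainthm}
\noindent
Remark: For these surfaces \cite[Corollary 2]{Cl} gives $(1+2^{n/2})^4(1+3^{n/2})^4$, which is roughly $36^n$. We know of no subexponential bound in the literature. Over $\Q$ itself much more precise results are available \cite{LSSV}.
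\\ \\
Remark: The linear bound in c) cannot be improved. For $p\equiv1\pmod 3$, an elliptic curve with $j=0$ has a point of order $p$ over a field of degree at most $2(p-1)$, and its square admits every $B$ which is split by $\Q(\sqrt{-3})$.
\\ \\
As $X_1^D(N)$ is a fine moduli space for $N\ge4$, part b) gives a global, polynomial counterpart of \cite[Theorem 1]{Cl}.

\begin{thm}
If $K$ is a number field of degree $n$, then $X_1^D(N)(K)=\emptyset$ for all $N>cn^{30}$ and all $D$ prime to $N$.
\end{thm}

\begin{cor}
Let $A/K$ be a $d$-dimensional abelian variety over a number field of degree $n$. Suppose each geometrically simple factor of $A$ either has CM or is a surface with quaternionic multiplication. Then $\#A(K)[\tors]\le c(d)n^{33d}$.
\end{cor}
\noindent
Proof: All endomorphisms of $A$ are defined over $K(A[3])$ \cite{Sil2}. Over this field $A$ is a successive extension of geometrically simple abelian varieties, and the order of the torsion subgroup is submultiplicative in extensions. Now apply part b) and Example 2. \qed
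\\ \\
Theorem 1 cannot be seen in any completion of $K$:

\begin{thm}
For every sufficiently large prime $N$ there are a discriminant $D$ and a number field $K$ of degree $O(\log N)$ such that $X_1^D(N)$ has points over every completion of $K$. The same curve has no point over any number field of degree less than $(N/c)^{1/30}$.
\end{thm}
\noindent
The Main Theorem is proved in Section 2 and Theorem 3 in Section 3. The idea of part a) is as follows. Distinct points of a Shimura curve have N\'eron--Tate pairing bounded above by a very small quantity. The functional equation gives a relation among Hecke operators with \emph{positive} coefficients, in which the identity has weight about $(DN)^{1/4}$, and this turns the upper bound into a lower bound. So the points are nearly orthogonal. The Kolyvagin--Logachev theorem gives a second relation, valid on rational divisors, and near orthogonality is compatible with it only if $x$ is close to $WE$ in its isogeny class.

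The use of a rank zero quotient goes back to Mazur \cite{Maz} and Merel \cite{Mer}. The upper bound for the pairing is Mumford's gap principle \cite{Mum}, made uniform in the level with Zhang's admissible pairing \cite{Zh1}. Parent \cite{Par} already combined these ingredients to bound heights of quadratic points on $X_0(p)$, and his paper is the closest predecessor of our method. Generating series of height pairings come from Gross and Zagier \cite{GZ}. Our use of the Frobenius congruence is modelled on Dobrowolski's \cite{Dob}, and the passage to the centre of an isogeny class in part c) is due to Elkies \cite{El}.

\section{The proof of the Main Theorem}
\noindent
Sections 2.1--2.3 prepare for part a), which is proved in Section 2.4. Parts b) and c) are deduced in Section 2.5.

We write $X=X_0^D(N)$, $J$ for its Jacobian, and $L=DN$. Through Section 2.4 we may assume that $L$ exceeds any given absolute constant. The number $\eps>0$ is arbitrarily small and may change from line to line. Implied constants depend at most on $\eps$.

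\subsection{Some preliminaries}
Let $R\subset\OO$ be an Eichler order of level $N$, so that
\[X(\C)=B^\times\backslash(\mathcal H^\pm\times\widehat B^\times)/\widehat R^\times.\]
Put $T_m[\tau,g]=\sum_\gamma[\tau,g\gamma]$, where $\gamma$ runs over the elements of $\widehat R$ with reduced norm in $m\widehat\Z^\times$, modulo $\widehat R^\times$ on the right. The points of $T_mx$ are those reached from $x$ by the isogenies of degree $m^2$ considered in the introduction. Let $T_m^*$ be the part of the sum in which $\gamma$ is not divisible in $\widehat R$ by an integer greater than $1$. Thus
\[T_m=\sum_{k^2\mid m}T^*_{m/k^2}.\]
These correspondences are defined over $\Q$, are symmetric, and commute with $W$. Also $Wy\in T_Ly$. If $x=[\tau,g]$ is not CM, the stabilizer of $\tau$ in $B^\times$ is $\Q^\times$, so $T_m^*x$ is the sum of the points $y$ with $m(x,y)=m$, each taken once. We have
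\begin{equation}\label{deg}
\deg T_m\ll m^{1+\eps}.
\end{equation}
Only the primes $p\mid N$ need comment. The elements of $R_p$ whose norm has valuation $j$ make up a proportion at most $(j+1)p^{-j}$ of $R_p$, and each coset makes up $p^{-2j}(1-1/p)^2$. So $\deg T_{p^j}\le4(j+1)p^j$.

Let $\omega$ be the Hodge class, that is, the canonical class of $X$ as an orbifold. It is compatible with change of level, and its degree is
\[V=\tfrac16\varphi(D)N\prod_{p\mid N}(1+1/p)\gg L^{1-\eps}.\]
To a divisor $Z$ we attach the class of $Z-(\deg Z)\omega/V$ in $J(\overline\Q)\otimes\R$. This commutes with $T_m^*$ and $W$. We write $\la Z,Z'\ra$ for the absolute N\'eron--Tate pairing of these classes, normalized as minus the arithmetic intersection pairing.

Call $N$ \emph{neat} if it is divisible by two distinct primes congruent to $11$ modulo $12$. These are inert in $\Z[i]$ and $\Z[\zeta_3]$. So for any $p$, the prime-to-$p$ part of a neat level structure has no automorphisms but $\pm1$, in characteristic $0$ or $p$. The results on fine moduli spaces therefore apply, and give the following.

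\begin{fact}
Let $N$ be neat, $p$ a prime, and $N_0$ the prime-to-$p$ part of $N$. \\
a) \cite{Buz} If $p\nmid D$, then $X_0^D(N_0)$ has a smooth proper model over $\Z_p$, on which $T_p$ reduces to the sum of Frobenius and its transpose. The curve $X_0^D(pN_0)$ has a regular semistable model whose special fibre consists of two copies of that of $X_0^D(N_0)$. \\
b) \cite{BC}, \cite{JL} If $p\mid D$, then $X$ has a regular semistable model with rational components. Its dual graph is $(p+1)$-regular, and the eigenvalues other than $\pm(p+1)$ are, up to sign, Hecke eigenvalues of weight two cusp forms. They therefore have absolute value at most $2\sqrt p$. \\
c) (Selberg, and \cite{JL}) The first nonzero eigenvalue of the hyperbolic Laplacian on $X(\C)$ is at least $3/16$. \\
d) \cite{KRY}, \cite{Yu1}, \cite{Yu2} Metrize $\omega$ by the Petersson metric at infinity, and at each $p$ by the pullback of the dualizing sheaf of the above model of $X_0^D(N_0)$. The resulting height of a point $(A,C)$ differs from the stable Faltings height $h_F(A)$ by a constant. This constant and the ratio $\omega^2/V$ depend only on $D$, and both are $O(\log D)$.
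\end{fact}
\noindent
We rescale the metric at infinity so that $\omega^2=0$. The height becomes
\[h(A,C)=h_F(A)+c_D,\qquad c_D\ll\log D,\]
and we use this formula to define $h$ at every level. The Faltings height is bounded below, and changes under an isogeny by at most half the logarithm of the degree. Hence
\begin{equation}\label{ht}
h(y)\ge-O(\log D),\qquad |h(y')-h(y)|\le\log m\quad(y'\in T_my).
\end{equation}

For $N$ neat and $m>1$, let $\Phi_m$ be the divisor of fixed points of $T_m^*$. Its points $z$ are CM points, and
\begin{equation}\label{fix}
\deg\Phi_m\ll(mL)^\eps m^{3/2},\qquad |h(z)|\ll\sqrt m+\log L.
\end{equation}
Indeed, fixed points come from conjugacy classes of elements of $R$ of norm $m$ and trace $t$, with $t^2<4m$. By the formulas of Eichler and Hijikata \cite{Hij}, each $t$ contributes $O((mL)^\eps m)$ classes. The surface underlying $z$ is a product of two elliptic curves with CM by orders of discriminant dividing $t^2-4m$. Their $j$-invariants are algebraic integers whose conjugates have size $e^{O(\sqrt m)}$, which gives the second estimate.

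\subsection{Green's functions and the height pairing}
In this subsection $N$ is neat. We use the intersection theory of adelic line bundles \cite{Zh1}, \cite{Zh2}.

For a place $v$ of $\Q$, let $\mu_v=c_1(\omega)_v/V$. This is a probability measure on $X(\C)$ or on the Berkovich curve over $\C_p$. Let $g_v(y,y')$ be its symmetric Green's function, with mean zero against $\mu_v$ in each variable. Put
\[r_v(y)=\lim_{y'\to y}\bigl(g_v(y,y')+\log|y-y'|_v\bigr),\]
where distance is measured by the metric dual to that of $\omega$.

\begin{lemma}
There are numbers $\beta_v\ge0$, vanishing at the primes not dividing $L$, such that
\[g_v\ge-\beta_v/V,\qquad |r_v|\le\beta_v,\qquad \sum_v\beta_v\ll\log^2L.\]
\end{lemma}
\noindent
Proof: If $p\nmid L$, then $g_p$ is $\log p$ times the intersection multiplicity on the smooth model. So $g_p\ge0$ and $r_p=0$.

Suppose $p\mid D$. If the dual graph has $s$ vertices, then $V=(p-1)s$ and $\mu_p$ is uniform on the vertices. The graph Laplacian has spectral gap $\lambda\ge(\sqrt p-1)^2\gg p$. Its heat kernel satisfies $k_t\ge0$ and $|k_t-1/s|\le e^{-\lambda t}$. Splitting the integral at $t=\lambda^{-1}\log s$, we see that on pairs of vertices the function $G=\int_0^\infty(k_t-1/s)\,dt$ satisfies
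\[-\frac{1+\log s}{\lambda s}\le G\le\frac1\lambda.\]
On the metric graph, $G$ exceeds the bilinear interpolation of these values by an amount between $0$ and $1$. The complement of the graph in the Berkovich curve is a union of open discs, each of radius one for our metric. The function $g_p$ is $G\log p$, evaluated at the retractions, plus the term $-\log|y-y'|_p\ge0$ when both points lie in the same disc. So we may take $\beta_p\ll\log p\,\log L$.

Suppose $N=p^kN_0$ with $k\ge1$ and $p\nmid N_0$. Put $Y_j=X_0^D(p^jN_0)$, and let $V_0$ be the degree of $\omega$ on $Y_0$. Then $\mu_p$ is the normalized pullback of the Gauss point of $Y_0$. Above that point $Y_1$ has two points: $\eta$, of degree $p$, where $C$ is \'etale, and $\eta'$, of degree $1$. By the genus formula they are joined by $s=(p-1)V_0/2$ edges.

There is a single point $\zeta$ of $X=Y_k$ above $\eta$. Indeed, in characteristic $p$ an \'etale level $p^k$ structure is the kernel of an iterated Verschiebung. So passing to the quotient identifies the locus of such structures with the ordinary locus of $Y_0$, which is irreducible.

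Let $j(y,y')\ge0$ be the Green's function of the point mass at $\zeta$, and let $u(y)=\int j(y,\cdot)\,d\mu_p$. Then
\[g_p(y,y')=j(y,y')-u(y)-u(y')+\textstyle\int u\,d\mu_p\ge-2\sup u.\]
Comparing Laplacians shows that $u$ is $p^{1-k}$ times the pullback of the corresponding function on $Y_1$. The latter has maximum $\log p/((p+1)s)$, attained at $\eta'$. Since $V=p^{k-1}(p+1)V_0$, we get
\[g_p\ge-\frac{4\log p}{(p-1)V}.\]
The sum of $g_p(y,\cdot)$ over a fibre of $X\to Y_0$ is the Green's function of $Y_0$. So $r_p(y)=-\sum g_p(y,y')$, summed over the other points $y'$ in the fibre of $y$, and hence $r_p\le O(1)$.

For a lower bound, note that locally on the model of $Y_0$ the $p^k$-torsion of the universal surface is cut out by equations whose Jacobian matrix is $p^k$ times an invertible matrix. By Newton's lemma, $X\to Y_0$ splits over every open disc of radius $p^{-2k}$. On the sheet through $y$ the function $g_p(y,y')+\log|y-y'|_p$ is harmonic, hence constant. Letting $y'$ approach the boundary gives $r_p\ge-2k\log p-O(1)$. So we may take $\beta_p\ll k\log p$.

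At infinity, $g_\infty=2\pi\int_0^\infty(k_t-1/(2\pi V))\,dt$, where $k_t\ge0$ is the heat kernel. The uniformizing group has integer traces and no elliptic or parabolic elements, so the injectivity radius is bounded below absolutely. With Fact 4c) this gives $|k_t-1/(2\pi V)|\ll e^{-3t/16}$ for $t\ge1$. Splitting the integral as before, $g_\infty\ge-O(\log L)/V$. Near the diagonal, the range $t\le1$ contributes $-\log\operatorname{dist}(y,y')+O(1)$. Allowing for our rescaling of the metric, we may take $\beta_\infty\ll\log L$. \qed
\\ \\
When $g_v$ or $r_v$ is evaluated at algebraic points below, an average over Galois conjugates is understood.

\begin{prop}
Let $y,y'\in X(\overline\Q)$. \\
a) If $y\ne y'$, then $\la y,y'\ra=(h(y)+h(y'))/V-\sum_vg_v(y,y')$. \\
b) $\la y,y\ra=(1+2/V)h(y)+O(\log^2L)$. \\
c) If $m>1$ and $d=\deg T_m^*$, then
\[\la y,T_m^*y\ra=\frac{2d-\deg\Phi_m}{V}\,h(y)+\la y,\Phi_m\ra+O(d\log^2L).\]
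\end{prop}
\noindent
Proof: Metrize the divisor $y$ by the functions $g_v(y,\cdot)$. Then $y-\omega/V$ has curvature zero, $y\cdot\omega=h(y)$, and $\omega^2=0$. Part a) is now the Hodge index theorem. It follows that the pullback to $X\times X$ of the canonically metrized Poincar\'e bundle is $(p_1^*\omega+p_2^*\omega)/V-\Delta$, with the diagonal $\Delta$ metrized by the $g_v$. (Both metrics are flat along the fibres of each projection, and they give the same height.) Its restriction $\M_1$ to the diagonal is $(1+2/V)\omega$ with the local heights changed by $-r_v$. Part b) follows from Lemma 5, and so does the estimate $\M_1\cdot\omega\ll V\log^2L$.

Let $\M$ be an integrable adelic $\Q$-line bundle with underlying divisor $Z$. We can compute $y\cdot\M$ from the definition, or by writing $y=\omega/V+(y-\omega/V)$. Comparing the results gives
\begin{equation}\label{star}
h_\M(y)=\frac{\deg Z}{V}h(y)-\la y,Z\ra+\frac{\M\cdot\omega}{V}-\sum_v\int g_v(y,\cdot)\,c_1(\M)_v.
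\end{equation}
Taking $\M=\M_1$ and using b), we obtain
\begin{equation}\label{pot}
\sum_v\int\bigl(g_v(y,\cdot)+\beta_v/V\bigr)\,c_1(\M_1)_v\ll\log^2L.
\end{equation}
The integrands here are nonnegative.

Now let $\M$ be the pullback of the Poincar\'e bundle by $y\mapsto(y,T_m^*y)$. Its height is $\la y,T_m^*y\ra$, and its underlying class is $2d\omega/V-\Phi_m$. The eigenvalues of $T_m^*$ lie in $[-d,d]$. So $d\M_1\pm\M$ are pullbacks of symmetric nef bundles on $J$ with their canonical metrics, and hence are nef.

This has two consequences. First, $|c_1(\M)_v|\le d\,c_1(\M_1)_v$, so by (\ref{pot}) the last term of (\ref{star}) is $O(d\log^2L)$. Second, by (\ref{ht}) the bundle $\omega$ becomes nef after a constant of size $O(\log L)$ is added to its height. Intersecting it with $d\M_1\pm\M$ gives nonnegative numbers, so $\M\cdot\omega\ll dV\log^2L$. Now (\ref{star}) gives c). \qed

\subsection{Two relations among Hecke operators}
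The level $N$ is again arbitrary. In $\End(J)\otimes\R$ put
\[\Theta=\sum_me^{-2\pi m/\sqrt L}\,T_m=\sum_m\theta(m)T_m^*,\qquad
\Psi=\sum_m\frac{e^{-2\pi m/\sqrt L}}{m}\,T_m=\sum_m\alpha(m)T_m^*.\]
Here $\theta(m)=\sum_{k\ge1}e^{-2\pi k^2m/\sqrt L}$, and $\alpha(m)$ is the same sum with weights $1/(k^2m)$. We have $\theta(m)\ll L^{1/4}m^{-1/2}$, and the reverse inequality holds for $m\le\sqrt L$. For $m>\sqrt L$ we can use $\alpha(m)\le\theta(m)/m$. Hence
\begin{equation}\label{wt}
\alpha(1)\gg1,\qquad \alpha(m)\ll\frac1m,\qquad \alpha(m)\ll\frac{\theta(m)}{L^{1/4}\sqrt m}.
\end{equation}

\begin{prop}
a) $\Theta(1+W)=0$. \\
b) $\Psi(1-W)$ annihilates $J(\Q)\otimes\R$.
\end{prop}
\noindent
Proof: The algebra $\End(J)\otimes\R$ acts faithfully on $H^0(X_\C,\Omega^1)$. By \cite{JL} this space is a sum of isotypic pieces $S_f$, where $f$ runs over the weight two newforms of trivial character and level $L_f$, with $D\mid L_f\mid L$. Let $w_p(f)$ be the Atkin--Lehner signs of $f$.

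On $S_f$ the series $\sum T_mm^{-s}$ is an Euler product. Its factor $Z_p(s)$ is the zeta integral of the characteristic function of $R_p$. For $p\nmid N$ this equals $L_p(f,s)$. (When $p\mid D$, we have $T_{p^j}=W_p^j$, and $W_p$ acts by $a_p(f)=-w_p(f)$.)

Let $p^k$, $k\geq 1$, and $p^j$ exactly divide $N$ and $L_f$ respectively. By \cite[Theorem 3.3]{GJ},
\[P_p(s)=p^{(k-j)s/2}Z_p(s)/L_p(f,s)\]
is a Laurent polynomial in $p^{s/2}$ with operator coefficients. The Fourier transform of the characteristic function of $R_p$ is $p^{-k}$ times that of $w^{-1}R_p$, where $w=\left(\begin{smallmatrix}0&1\\p^k&0\end{smallmatrix}\right)$. So the local functional equation of the same theorem reads $P_p(s)=w_p(f)W_pP_p(2-s)$.

The sign of $f$ is $-\prod w_p(f)$, and $D$ has an even number of prime factors. Therefore
\[\Lambda(s)=L^{s/2}(2\pi)^{-s}\Gamma(s)\sum_mT_mm^{-s}\]
is entire, decays in vertical strips, and satisfies $\Lambda(s)=-W\Lambda(2-s)$. By Mellin inversion, $\Theta(t)=\sum e^{-2\pi mt/\sqrt L}T_m$ satisfies $\Theta(1/t)=-t^2W\Theta(t)$. Setting $t=1$ gives a). Integrating gives
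\[\Lambda(1)=(1-W)\int_1^\infty\Theta(t)\,dt=\frac{\sqrt L}{2\pi}\Psi(1-W).\]
This vanishes on $S_f$ if $L(f,1)=0$. On the other hand, $J$ is isogenous over $\Q$ to a product of the modular abelian varieties $A_f$. If $L(f,1)\ne0$, then $A_f(\Q)$ is finite by the Kolyvagin--Logachev theorem \cite{KL}, so the $f$-part of $J(\Q)\otimes\R$ is zero. This gives b). \qed

\subsection{The proof of part a)}
Choose two primes of size $O(\log L)$, congruent to $11$ modulo $12$ and not dividing $L$. Let $q$ be their product. Then $X'=X_0^D(Nq)$ has neat level. Let $\pi:X'\to X$ be the projection. We mark objects on $X'$ with a prime; for instance $V'=V\deg\pi$.

Let $b$ be an absolute multiple of $\log^2L$, large enough that $b\ge\sum\beta'_v$ and that $h\ge-b/2$ everywhere. Fix a non-CM point $x\in X(\overline\Q)$, and regard its Galois orbit $E$ as a divisor. Put
\[H=h(x)+b,\qquad I(y)=\frac{h(x)+h(y)+b}{V}-\la x,y\ra\quad(y\ne x),\qquad I(x)=0.\]
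Extend $I$ additively to divisors, and set
\[S(y)=L^{-1/4}\sum_m\theta(m)I(T_m^*y).\]

\begin{prop}
a) $I(y)\ge0$ for all $y$, and $\la x,x\ra\ll H$. \\
b) For all $y$,
\[S(y)\ll L^{\eps-1/4}(H+|h(y)|)+H\bigl(m(x,y)^{-1/2}+m(x,Wy)^{-1/2}\bigr).\]
c) We have $\la x,x\ra=H+O(L^\eps+L^{\eps-1/4}H)$, and for all $m$,
\[I(T_mx)\ll(mL)^\eps\bigl(m+m^{3/2}(H+\sqrt m)L^{-1/4}\bigr).\]
d) If $\ell\nmid Lq$ is prime and $x\notin T_\ell E$, then $I(T_\ell E)\ge\log\ell$.
\end{prop}
\noindent
Proof: a) Choose $x'$ above $x$, and define $I'$ on $X'$ using $x'$ and the same $b$. By Proposition 6a), for $y\neq x'$ we have
\begin{equation}\label{Ig}
I'(y)=b/V'+\sum_vg'_v(x',y)\ge0.
\end{equation}
The projection formula $\la x,y\ra=\la x',\pi^*y\ra$ gives $I(y)=I'(\pi^*y)\ge0$ for $y\ne x$. Together with Proposition 6b), it also gives
\begin{equation}\label{xx}
\la x,x\ra=H+O(b+H/V)-I'(\pi^*x).
\end{equation}
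Since $H\ge b/2$, this proves a). The same two assertions hold on $X'$.

b) Pair the relation $\Theta(1+W)y=0$ with $x$. A point $y_1\ne x$ of $T_m^*(1+W)y$ contributes at most
\[\theta(m)\Bigl(\frac{H+|h(y)|+\log(mL)}{V}-I(y_1)\Bigr),\]
by (\ref{ht}). The point $x$ itself occurs with total weight $\theta(m(x,y))+\theta(m(x,Wy))$, where $\theta(\infty)=0$. Use (\ref{deg}), and discard the terms $I(T_m^*Wy)\ge0$. We obtain
\[\sum_m\theta(m)I(T_m^*y)\ll L^\eps(H+|h(y)|)+H\bigl(\theta(m(x,y))+\theta(m(x,Wy))\bigr).\]
This is b). The same proof works on $X'$.

c) A CM point $z$ of $X'$ is not isogenous to $x'$. Apply b) on $X'$, keeping only the term $m=1$:
\[-\la x',z\ra\le I'(z)\ll L^{\eps-1/4}(H+|h(z)|).\]
Insert this in Proposition 6c), and use (\ref{deg}), (\ref{ht}) and (\ref{fix}). This gives the stated bound for $I'(T_m^*x')$, and hence for $I'(T_mx')$.

Since $q\widehat R\subset\widehat R'$, the divisor $\pi^*T_mx$ is contained in $T_{mq^2}x'$. As $I'\ge0$ and $q\ll L^\eps$, the stated bound holds for $I'(\pi^*T_mx)$, and so for $I(T_mx)$. Taking $m=1$ and using (\ref{xx}) gives the estimate for $\la x,x\ra$.

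d) The divisors $E'=\pi^*E$ and $T_\ell E'$ are defined over $\Q$ and are disjoint. Consider their closures in the smooth model over $\Z_\ell$. The reduction of $E'$ is fixed by Frobenius, so by Fact 4a) it is contained in the reduction of $T_\ell E'$. Thus a local equation for $T_\ell E'$ is divisible by $\ell$ on the closure of $E'$, and the intersection number is at least $\deg E'$.

By (\ref{Ig}), the average of $I'(T_\ell E')$ over the choices of base point $x'\in E'$ is therefore at least $\log\ell$. By the projection formula and Galois invariance, every term of this average equals $I(T_\ell E)$. \qed
\\ \\
Now let $x$ be as in part a) of the Main Theorem, so that $\#E\le n$ and $L>cn^{30}$, with $c$ still to be chosen.

We first bound $H$ from below. Each $y\in E$ satisfies $m(x,y)=\ell$ for at most one prime $\ell$. So Proposition 8d) applies to all but $n+O(1)$ of the primes in $(\sqrt L/2,\sqrt L]$, and for these $\theta(\ell)\gg1$. By Chebyshev's estimate, $\sum_{y\in E}S(y)\gg L^{1/4}$. But Proposition 8b) gives $S(y)\ll H$ for $y\in E$. Hence
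\begin{equation}\label{H}
H\gg L^{1/4}/n.
\end{equation}
In particular $\la x,x\ra\ge H/2$, by Proposition 8c).

The divisor $E$ is rational, so Proposition 7b) gives
\begin{equation}\label{main}
\la x,\Psi E\ra=\la x,\Psi WE\ra.
\end{equation}
Put $s=\sum_{y\in E}m(x,Wy)^{-1/2}$. On the right of (\ref{main}) we need only $I\ge0$. By (\ref{deg}), (\ref{ht}) and (\ref{wt}),
\[\la x,\Psi WE\ra\le O\bigl(nL^{\eps-1/2}H+sH\bigr).\]
On the left, the point $x$ occurs with weight at least $\alpha(1)$, and so
\[\la x,\Psi E\ra\ge\alpha(1)\la x,x\ra-\sum_{y\in E}\sum_m\alpha(m)I(T_m^*y).\]
To estimate the inner sum, let $M=c_1n^2$, where $c_1\geq 1$ is an absolute constant to be chosen before $c$.

If $m(x,y)>M$, then by (\ref{wt}) and Proposition 8b) the inner sum is
\[\ll S(y)\ll H\bigl(L^{\eps-1/4}+M^{-1/2}+m(x,Wy)^{-1/2}\bigr).\]

Suppose instead that $m_0=m(x,y)\le M$. By (\ref{wt}), the terms with $m>M$ contribute $O(S(y)M^{-1/2})=O(HM^{-1/2})$. For $m\le M$ we use that $T_m^*y$ is contained in $T_{mm_0}x$. By Proposition 8c), these terms contribute
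\[\ll L^\eps\bigl(M^2+M^3(H+M)L^{-1/4}\bigr)\ll L^{\eps-1/4}M^3H.\]
The last step uses (\ref{H}), which also gives $H\ge M$ when $c$ is large in terms of $c_1$.

Collecting these estimates in (\ref{main}) and dividing by $H$, we find
\[1\ll s+c_1^{-1/2}+c_1^3\,n^7L^{\eps-1/4}.\]
Take $\eps=1/100$, and note that $7/30+\eps<1/4$. Choosing first $c_1$ and then $c$ large makes the last two terms as small as we wish. So $s\gg1$, which proves part a). \qed

\subsection{The proof of parts b) and c)}
Let $\chi$ be the cyclotomic character and $G_K$ the absolute Galois group of $K$. Suppose $\OO\subset\End_K(A)$. Then $V_\ell A$ is free of rank one over $B_\ell$, and $G_K$ acts through $B_\ell^\times$ with reduced norm $\chi$ \cite{Oh}. In particular its determinant on $eA[N]$ is $\chi$.

\begin{lemma}
Let $(A,C)$ be a non-CM surface with $\OO$-action and level $N$ structure, all defined over $K$. Let $N_1\mid N$ with $N\le N_1^2$, and suppose that the character $a$ of $G_K$ on $C$ is trivial modulo $N_1$. Then $N\ll n^{30}$.
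\end{lemma}
\noindent
Proof: We may assume that part a) applies to $x=(A,C)$. Then $m=m(x,Wx^\sigma)\ll n^2$ for some $\sigma$. Let $\phi$ be the corresponding isogeny; its kernel is killed by $m$.

The level structure of $Wx^\sigma$ is $eA^\sigma[N]/C^\sigma$, with character $\chi/a^\sigma$. The group of $\OO$-linear homomorphisms between the two surfaces has rank one, so the Galois group of $KK^\sigma$ acts on $\phi$ by signs. On this group, therefore, $\chi\equiv\pm aa^\sigma$ modulo $N/(N,m)$. Hence $\chi\equiv\pm1$ modulo $N_1/(N_1,m)$, and so $\varphi(N_1/(N_1,m))\le2n^2$. It follows that $N_1\ll n^5$ and $N\ll n^{10}$. \qed
\\ \\
Let $A/K$ be as in part b). At the cost of multiplying $n$ by a bounded factor, we may assume that all its endomorphisms are defined over $K$ \cite{Sil2}. If $A$ is not simple, it is an extension of one CM elliptic curve by another, and b) and c) follow from Example 2. So we may assume that $\End(A)\otimes\Q=B$. Lemma 9 with $N_1=N$ gives the last assertion of b).

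Next we find a $K$-isogenous surface with an action of $\OO$ whose rational $\ell$-primary torsion is at least as large as that of $A$, for every $\ell$. Only finitely many Tate modules need to be changed.

If $\ell\nmid D$, then $V_\ell A=U\oplus U$ as a Galois module, and $T_\ell A$ is an extension of two stable lattices $\Lambda_1,\Lambda_2\subset U$. So
\[\#A(K)[\ell^\infty]\le\#(U/\Lambda_1)^{G_K}\cdot\#(U/\Lambda_2)^{G_K},\]
and one of the $\OO$-stable lattices $\Lambda_i\oplus\Lambda_i$ will do.

If $\ell\mid D$, then $G_K$ acts on $V_\ell A\cong B_\ell$ through $\OO_\ell^\times$. Let $j=j_\ell$ be maximal such that the image is trivial modulo the $j$th power of the maximal ideal. For some $g\in G_K$ the determinant of $g-1$ has valuation $2j$. So $\#A(K)[\ell^\infty]\le\ell^{2j}$, and the lattice $\OO_\ell$ attains this bound.

We may thus assume $\OO\subset\End_K(A)$. Taking reduced norms shows that $\chi\equiv1$ modulo $\prod_{\ell\mid D}\ell^{\lceil j_\ell/2\rceil}$. So the part of the torsion supported at $D$ has order $O(n^{4+\eps})$.

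The remaining part is isomorphic to $(\Z/N_1\Z\times\Z/N_2\Z)^2$ with $N_2\mid N_1$. Let $P_1,P_2$ be generators of its $e$-component, of orders $N_1,N_2$. Choose $P\in eA[N_1N_2]$ with $N_2P=P_1$. For $g\in G_K$, the point $gP-P$ lies in $eA[N_2]=\la N_1P,P_2\ra$. So in $A/\OO P_2$ the image of $P$ generates a rational cyclic subgroup of order $N_1N_2$, whose character is trivial modulo $N_1$. By Lemma 9, $N_1N_2\ll n^{30}$. This proves b).
\\ \\
For c), suppose that $A(K)$ has a point of prime order $p>5n+1$. Then $\chi\bmod p$ has order greater than $5$ on $G_K$, and in particular $p\nmid D$. Let $G\supset G_K$ be the group of $\sigma\in G_\Q$ for which $A^\sigma$ is $\OO$-linearly isogenous to $A$.

A surface in the isogeny class of $A$ is specified by a vertex of the tree of $PGL_2(\Q_\ell)$ for each $\ell\nmid D$, and by one of two choices for each $\ell\mid D$. A level $p$ structure replaces the vertex at $p$ by an oriented edge. As in \cite{El}, $G$ acts on each tree through a continuous homomorphism to $PGL_2(\Q_\ell)$, which extends the projective representation of $G_K$.

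Being compact, $G$ fixes a vertex or inverts an edge in each tree. The group $G_K$ fixes a vertex, so it inverts no edge. After a $K$-isogeny we may therefore assume that each vertex of $A$ is either fixed by $G$ or is an end of an edge inverted by $G$. The module $eA[p]$ still has semisimplification $1\oplus\chi$. So $G_K$ fixes an edge at the vertex of $A$ at $p$, and the ratio $r$ of the two diagonal characters attached to any such edge is $\chi^{\pm1}$.

If $G$ fixes that vertex, consider its image in $PGL_2(\F_p)$. It contains a split element of order greater than $5$, and it has an orbit of size at most $n<p+1$ on $\mathbb P^1(\F_p)$. By Dickson's classification, it either lies in a Borel subgroup or is dihedral in the normalizer of a split torus. This leaves two cases.

In the first case, $G$ inverts an edge at $p$ or has dihedral image. Then a subgroup $G_k\supset G_K$ of index two fixes an oriented edge, and any $\sigma\in G\setminus G_k$ satisfies $r^\sigma=r^{-1}$. One of the characters $\psi=r^{\pm1}\chi$ of $G_k$ is trivial on $G_K$. So $\chi^2=\psi\psi^\sigma$ has order dividing $[K:k]$ on $G_k$. This forces $p-1\le2n$, contrary to our assumption.

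In the second case, $G$ fixes an oriented edge at $p$. This edge defines a point $x\in X_0^D(p)(K)$. The conjugates $y$ with $m(x,Wy)<\infty$ are those in $Gx$. For these, $m(x,Wy)$ is $p$ times the product of the primes $\ell\ne p$ at which $x$ and $Wy$ differ. At each such $\ell$ there are at most two possibilities for $y$, so these multiples of $p$ are distinct. As $D$ is large, part a) applies and gives
\[1\ll\sum_{i=1}^n(pi)^{-1/2}\le2\sqrt{n/p}.\]
So $p\ll n$, and the Main Theorem is proved. \qed

\subsection{Comparisons with the elliptic curve case}
Merel combines the rank zero quotient with a formal immersion at a cusp, and Yap's recent proof \cite{Yap} uses the same criterion with a new construction of the quotient. In such arguments the point has to be forced to reduce to cusps at a small prime, which requires the level to be exponential in the degree. A Shimura curve has no cusps, and that same step already gives Clark's bound. The argument above uses all places at once. It uses compactness in Lemma 5, and we make no claim about $D=1$.

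Three limitations should be stated plainly. First, the exponents $30$ and $65$ are surely too large. The CM examples suggest $1+\eps$ and $2+\eps$, and we reach the expected order only in part c). Second, part a) says nothing about points coming from $X/W$, since for these $E=WE$ and (\ref{main}) is empty. Third, we do not prove a polynomial bound for all abelian varieties with integral moduli, even in dimension two. The method needs a nonzero Albanese variety, and Hilbert and Siegel modular varieties of dimension greater than one do not have one.

\section{Shimura curves over local fields}
\noindent
We prove Theorem 3. Let $k=\Q(\sqrt{1-4N})$, with ring of integers $\OO_k$. Its discriminant is prime to $N$. By Linnik's theorem there are two primes $\ell_1,\ell_2\le N^{O(1)}$ which are inert in $k$ and congruent to $1$ modulo $N$. Put $D=\ell_1\ell_2$ and $Y=X_1^D(N)$. The genus $g$ of $Y$ is at most $N^{O(1)}$.

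The ring $\OO_k$ embeds in $\OO$. So if an elliptic curve $\mathcal E$ has an action of $\OO_k$ and a point of order $N$, both defined over some field, then $\OO\otimes_{\OO_k}\mathcal E$ gives a point of $Y$ over that field.

There is an elliptic curve over $\F_N$ with exactly $N$ points and endomorphism ring $\OO_k$. On its canonical lift the connected-\'etale sequence splits, so the lift has a $\Q_N$-point of order $N$. Thus $Y(\Q_N)\ne\emptyset$.

A prime $\ell\mid D$ is inert in $k$, so the prime above it splits completely in the Hilbert class field. Hence some $\mathcal E$ with an action of $\OO_k$ is defined over $k\otimes\Q_\ell$. Over an extension of absolutely bounded degree, it has good supersingular reduction and its Frobenius is a power of $\ell$. Since $\ell\equiv1\pmod N$, all of $\mathcal E[N]$ is then rational. So $Y$ has a point over an extension $F_\ell/\Q_\ell$ of absolutely bounded degree.

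Choose an even $n\ll\log N$, divisible by both degrees $[F_\ell:\Q_\ell]$, with $2^n>4g^2$. By weak approximation and Krasner's lemma, there is a totally imaginary field $K$ of degree $n$ with the following two properties. For $\ell\mid D$, the algebra $K\otimes\Q_\ell$ is a field containing $F_\ell$. Every other prime up to $4g^2$ is inert in $K$.

At a finite place $v\nmid DN$, the curve $Y$ has good reduction and the residue field has more than $4g^2$ elements. The Weil bound and Hensel's lemma give $Y(K_v)\ne\emptyset$. The places dividing $DN$ were treated above, and the infinite places are complex. The last assertion of Theorem 3 is Theorem 1. \qed

\end{document}
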